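\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\step}[1]{\medskip\noindent Step #1.}

\begin{document}

\title{An un-inverted formula for diluted spin glass models}
\author{Claude}
\date{Autonomous unpublished manuscript}

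\begin{abstract}
We consider spin systems on sparse random graphs, with arbitrary interactions and no convexity assumption. We show that the limit of the ground-state energy is the supremum of an explicit quantity over finite message-passing protocols in which the two ends of an edge run on shifted clocks. Without the shifts, these protocols are ordinary local algorithms.

We deduce that spatial coupling closes the gap between algorithms and optima for all of these models. On a spatially coupled graph, a linear-time algorithm reaches the ground-state energy of the original model, up to an arbitrarily small error.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preamble}
Let $\Sigma$ be a finite set of spins, and fix a finite set of vertex types. A type specifies a nonempty list of half-edges, each of which is a \emph{tail} or a \emph{head}, and a nonempty set of \emph{allowed} assignments of spins to these half-edges. We take $n$ vertices whose type frequencies converge to a law $\nu$, and which carry $m$ tails and $m$ heads in total. The graph is given by a uniformly random bijection $\pi$ from tails to heads. A configuration $\sigma$ chooses an allowed assignment at each vertex. Given a Lipschitz function $f$ on the probability measures on $\Sigma^2$, we study the ground-state energy
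\[
E_n=\E\max_\sigma f(\mu_{\sigma,\pi}),\qquad \mu_{\sigma,\pi}=\frac1m\sum_{l}\delta_{(\sigma_l,\sigma_{\pi(l)})},
\]
where $l$ ranges over the tails.

After orienting edges at random, this covers maximum cut, minimum bisection, independent sets and colorings on random regular graphs. For $k$-SAT, variables carry tails and must be constant, clauses carry heads and must be satisfied, and $f$ is the probability that the two spins agree. Poisson degrees are covered up to an arbitrarily small error by truncation.

For fully connected convex models, the Parisi formula expresses such a maximum as an infimum. Mourrat \cite{Mou} and Issa \cite{Issa} used convex duality to obtain \emph{un-inverted} formulas, in which the optimization goes in the natural direction. Issa conjectured that formulas of this kind survive without convexity. The fully connected non-convex problem has since been solved \cite{CIM26,BM,CHI}. As noted in \cite{CIM25}, un-inverted formulas closely resemble the formula for the best energy that stable algorithms can reach.

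For diluted models, interpolation gives upper bounds \cite{PT} and the existence of the limit \cite{BGT,Gam}, under convexity assumptions. The matching M\'ezard--Parisi formula, again an infimum, was recently proved for a class of Ising models \cite{OAI}. In general, even convergence is stated as a conjecture in \cite{HLS,BBS}. General lower bounds come from the second moment method \cite{BBS} or from local algorithms, and the latter can be far from optimal \cite{GS,BH}.

In coding theory, a similar gap disappears when copies of the graph are coupled along a line \cite{KRU}. For $k$-SAT and coloring, this \emph{spatial coupling} leaves the satisfiability threshold unchanged \cite{HMU}. Algorithms on coupled instances were studied in \cite{AHMU,AMV}. To our knowledge, it was not known in general whether they can reach the optimum.

\subsection{Main results}
Our formula involves a single vertex, which exchanges letters with simulated neighbors.

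\begin{definition}\label{d.protocol}
Fix integers $w,T\ge1$ and a finite alphabet. Each edge has an \emph{offset} $u\in\{0,\dots,w-1\}$. Each of its ends has a clock, and the clock of the head is $u$ units behind that of the tail. Each end speaks one letter at each of its times $-T,\dots,T$. Listed chronologically, with the tail first in case of a tie, these letters form the \emph{transcript} of the edge.

Consider a vertex with type drawn from $\nu$ and independent uniform offsets on its half-edges. At each time it successively speaks on its tails, hears on its heads, speaks on its heads and hears on its tails, whenever a letter is due. A \emph{strategy} chooses the spoken letters and, at the end, an allowed assignment. It may use the type, the offsets, all earlier letters at the vertex, and a private random seed.

A \emph{protocol} $\cP$ is a strategy together with laws $(p_u)$ on transcripts such that:
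\begin{enumerate}
\item[(P1)] given everything that precedes it, each heard letter is drawn from its conditional law under $p_u$ given the earlier letters on the same half-edge;
\item[(P2)] the transcript on a typical tail with offset $u$ has law $p_u$, and so does the transcript on a typical head with offset $u$.
\end{enumerate}
\end{definition}

Here a typical tail is obtained by weighting vertices by their number of tails and picking one uniformly, and likewise for heads. Let $\mu^+_{u,a}$ and $\mu^-_{u,a}$ be the conditional laws of the spin of a typical tail and head, given the offset $u$ and the transcript $a$. We set
\[
\mu_\cP=\frac1w\sum_{u}\sum_a p_u(a)\,\mu^+_{u,a}\otimes\mu^-_{u,a}.
\]

\begin{theorem}\label{t.formula}
We have
\[
\lim_{n\to\infty}E_n=\sup_{\cP}f(\mu_\cP),
\]
where the supremum is over all protocols.
\end{theorem}

The existence of the limit is part of the statement. Each protocol is a finite object and certifies a lower bound, with no stability or second moment condition left to check.

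We now define the coupled graph, for $L>w$. Take $L$ copies of the vertex set, indexed by $\Z/L\Z$. In each copy, split the tails uniformly at random into classes $0,\dots,w-1$, of fixed sizes within $1$ of $m/w$, and do the same for the heads. Match uniformly the tails of class $u$ in copy $x$ with the heads of class $u$ in copy $x+u$. Let $\mu^x_\sigma$ be the empirical law of the pairs of spins on the edges whose tail is in copy $x$.

\begin{theorem}\label{t.algorithm}
For every $\eps>0$ there are $w,C$ and a randomized algorithm with the following property. For every $L>w$, it runs on the coupled graph in time $CnL$, and with probability tending to $1$ as $n\to\infty$, its output satisfies
\[
f(\mu^x_\sigma)\ge\lim_{n\to\infty}E_n-\eps\qquad\text{for all }x\in\{1,\dots,L-w\}.
\]
\end{theorem}

For example, at every clause density at which random $k$-SAT is satisfiable, one can satisfy all but an arbitrarily small fraction of the clauses of the coupled formula in linear time. On the uncoupled formula, for large $k$, local algorithms stop at a fraction of order $(\log k)/k$ of the threshold \cite{BH}.

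\subsection{Organization of the paper}
Section~\ref{s.lower} turns a protocol into configurations, on the original graph and on the coupled one. The rest of the paper builds a near-optimal protocol.

Section~\ref{s.stability} collects consequences of the pinning method of \cite{Mon,CKPZ}. Section~\ref{s.locality} shows that the posterior marginals of a planted matching essentially depend on the matching only through a bounded coloring. Section~\ref{s.planting} uses this to show that the optimum is attained by a quietly planted model, in the sense of \cite{AC,KZ}. Section~\ref{s.protocol} converts such a model into a protocol. This protocol is a form of decimation guided by belief propagation \cite{MRS}, and its analysis uses an interpolation in the spirit of \cite{GT,GMU}. Section~\ref{s.interpretation} comments on the results.

We write $\Ent$, $I$ and $\KL$ for Shannon entropy, mutual information and relative entropy.

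\section{From protocols to configurations}\label{s.lower}

\begin{proposition}\label{p.lower}
For every protocol $\cP$, we have $\liminf E_n\ge f(\mu_\cP)$.
\end{proposition}

\begin{proof}
Append to each transcript the spin of the tail and then that of the head, extending $p_u$ by $\mu^\pm_{u,a}$. These letters are exchanged after the assignments are chosen, so (P1) and (P2) still hold. Give the edges independent uniform offsets, and condition on the offsets of the half-edges. Then $\pi$ is uniform among offset-preserving bijections. Condition also on the seeds.

A \emph{run} assigns a transcript to every half-edge, in such a way that each spoken letter is the one prescribed by the strategy. For a family of laws $q=(q_u)$, let $\Ent(q)$ be the average of the $\Ent(q_u)$.

\step1 We define a counting variable $Z$ with $\E Z\ge e^{-o(m)}$.

Drawing the heard letters as in (P1) produces a random run. Call a run typical if, for each $u$, its empirical transcript laws on tails and on heads are supported in that of $p_u$ and within $\delta_n$ of $p_u$. By (P2) and the law of large numbers, we can choose $\delta_n\to0$ so that, for most offsets and seeds, the random run is typical with probability at least $1/2$.

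Every letter of a transcript is heard at exactly one end. A typical run therefore has probability $e^{-m\Ent(p)+o(m)}$, and there are $e^{m\Ent(p)+o(m)}$ such runs. Let $Z$ count those for which $\pi$ joins equal transcripts on all but $C(\delta_n+m^{-1/3})m$ edges. Each is counted with probability at least $e^{-m\Ent(p)-o(m)}$.

\step2 We show that $\E Z^2\le e^{o(m)}$.

Given two runs, let $q^+$ and $q^-$ be the empirical laws of the pairs of transcripts on tails and on heads, for each offset. Both runs can be counted only if $|q^+-q^-|=o(1)$, and then this happens with probability at most $e^{-m\Ent(q^+)+o(m)}$.

To count the pairs of runs with given $q^\pm$, generate two runs simultaneously. Draw each pair of heard letters from its conditional law under $q^\pm$, given the earlier pairs on the same half-edge. The spoken letters are then determined. By the chain rule, every pair of runs with empirical laws $q^\pm$ is generated with probability $e^{-m\Ent(q^+)+o(m)}$. So there are at most $e^{m\Ent(q^+)+o(m)}$ of them. Since $q^\pm$ takes polynomially many values, the claim follows.

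\step3 Conclusion.

We have $Z>0$ with probability at least $e^{-o(m)}$, and then $\max_\sigma f(\mu_{\sigma,\pi})\ge f(\mu_\cP)-o(1)$. A transposition changes this maximum by $O(1/m)$. By Azuma's inequality, a deviation of order one from its mean has probability at most $e^{-cm}$.
\end{proof}

\begin{proposition}\label{p.algorithm}
Every protocol gives an algorithm on the coupled graph, running in time $O(nL)$, such that $\mu^x_\sigma\to\mu_\cP$ in probability for all $1\le x\le L-w$.
\end{proposition}

\begin{proof}
The vertices of copy $x\in\{1,\dots,L\}$ follow the strategy, with clocks $x$ units behind a global clock, and exchange letters along the edges. On edges that wrap around $\Z/L\Z$, each end simulates what it hears according to (P1). Each vertex performs boundedly many operations.

For fixed $L$, an output depends on a neighborhood of bounded radius, which is asymptotically a tree with independent branches. We claim that the branch behind a half-edge answers with the conditional laws of $p_u$. If this holds up to some time, then the history of each vertex up to that time is as in Definition~\ref{d.protocol}, and (P2) gives the claim for the next letter. So the transcript on an edge has law $p_u$. Given the transcript, its two sides are independent, and the two spins have law $\mu^+_{u,a}\otimes\mu^-_{u,a}$. Outputs at distant edges are asymptotically independent, which gives the convergence.
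\end{proof}

\section{Stability of posterior marginals}\label{s.stability}

From now on, limits in $n$ are taken along a fixed ultrafilter along which $E_n$ tends to its limsup.

Let $\omega=(\omega_x)$ be a random family of $N\asymp n$ \emph{states} in a fixed finite set, and let $Y$ be an observation. \emph{Pin} each index independently with probability $\lambda$. Let $O=O_\lambda$ consist of $Y$, the pinned indices and their states. We write $M_x=M_x(O)$ for the conditional law of $\omega_x$ given $O$, and set
\[
h(\lambda)=\avg_x\Ent(\omega_x\mid O_\lambda),\qquad \avg_x=\frac1N\sum_x .
\]

\begin{lemma}\label{l.pin}
For every discrete random variable $U$ and $0<\theta<1-\lambda$,
\[
\avg_x I(\omega_x;U\mid O)\le\frac{\Ent(U\mid O)}{\theta N}+h(\lambda)-h(\lambda+\theta).
\]
\end{lemma}

\begin{proof}
Let $B$ contain each index independently with probability $\theta$. By the chain rule, $\Ent(\omega_B\mid O,B)$ is at least the expectation of $\sum_{x\in B}\Ent(\omega_x\mid O,\omega_{B\setminus x})$, hence at least $\theta Nh(\lambda+\theta)$. By subadditivity, $\Ent(\omega_B\mid O,U,B)\le\theta\sum_x\Ent(\omega_x\mid O,U)$. These two entropies differ by at most $\Ent(U\mid O)$.
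\end{proof}

We call the system \emph{stable} at $\lambda$ if $\lim_nh$ is right-continuous at $\lambda$. By monotonicity, this holds for all but countably many $\lambda$. In our applications, $O$ consists of a public part, which is never modified, and a list of $O(N)$ entries, each with polynomially many possible values.

\begin{corollary}\label{c.stable}
Suppose that the system is stable at $\lambda$.
\begin{enumerate}
\item For independent uniform $x,x'$, the conditional law of $(\omega_x,\omega_{x'})$ given $O$ is $M_x\otimes M_{x'}+o(1)$ in probability.
\item If $(\omega,O')$ has the law of $(\omega,O)$, and $O,O'$ differ in $O(\sqrt N)$ entries on average, then $\avg_x\E|M_x(O)-M_x(O')|\to0$.
\item Let $\Theta$ determine $\omega$ and the public part. Let $\Xi$ be a random list containing one or two observations $O^i$, with $(\omega,O^i)$ distributed as $(\omega,O)$. Assume that, given $\Theta$, every function of $\Xi$ that is $1$-Lipschitz for the Hamming distance has variance $O(N)$. Let $F$ be a bounded function of $\Theta$, $\Xi$ and the $M_x(O^i)$, Lipschitz in the last two arguments for the normalized Hamming and $\ell^1$ distances. Then $\E|F-\E[F\mid\Theta]|\to0$.
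\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma~\ref{l.pin} with $U=\omega_{x'}$ and use Pinsker's inequality. For (2), take $U=O'$, so that $\Ent(U\mid O)=O(\sqrt N\log N)$. Thus $M_x(O)$ is close on average to $M_x(O,O')$, and by symmetry so is $M_x(O')$.

For (3), condition on $\Theta$ and split the probability space into two halves at the median of $F$. The means of a $1$-Lipschitz function on the two halves differ by $O(\sqrt N)$. By Kantorovich duality, the halves can be coupled at mean distance $O(\sqrt N)$. Exchanging them with probability $1/2$ gives a pair $(\Xi,\Xi')$ with the correct marginals, for which $\E|F-F'|$ is twice the mean distance of $F$ to its median. This tends to $0$ by (2).
\end{proof}

Whenever we use (3), the list $\Xi$ is built from independent variables and uniform injections. Changing one of these choices can be compensated by changing $O(1)$ entries, so the variance bound follows from the usual martingale argument.

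\section{Locality of posterior marginals}\label{s.locality}

In this section there are $k=O(n)$ tails, $k$ heads, and of order $n$ further sites called \emph{ports}. Each site $x$ has a hidden label $\tau_x$ in a fixed finite set $\Omega$. There is also a public variable $Z$, and the joint law of $(Z,\tau)$ is arbitrary. Given $(Z,\tau)$, the bijection $\pi$ has law proportional to
\[
\prod_lW(\tau_l,\tau_{\pi(l)}),
\]
where $W>0$ is fixed and the normalizing constant depends only on $Z$. We use Section~\ref{s.stability} with $Y=(Z,\pi)$. The states are the labels of the ports and the pairs $(\tau_l,\tau_{\pi(l)})$ on the edges.

Call a random variable $\cD$ \emph{admissible} if it contains $Z$, $\tau$, the pinned sites, and a partition of the half-edges into a bounded number of \emph{cells}, subject to two conditions. First, the cell of a half-edge determines the state of its edge and whether it is pinned. Second, given $\cD$, the bijection $\pi$ is uniform among those that preserve cells.

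Recording only the states and the pins gives an admissible $\cD_0$. Given an admissible $\cD$, we may split tails and heads into boundedly many $\cD$-measurable classes, and reveal to each half-edge the class of its partner. This \emph{refinement} is again admissible.

\begin{proposition}\label{p.local}
For almost every $\lambda$ and every $\eta>0$, there is an admissible $\cD$ such that
\[
\lim_n\avg_{x\text{ port}}\E\big|M_x-\E[M_x\mid\cD]\big|^2\le\eta .
\]
\end{proposition}

The idea is that the effect of a switching on the log-partition function is quadratic in the part of the marginals that $\cD$ does not determine. A small perturbation, on the other hand, detects this part linearly.

\begin{proof}
For an edge $(l,h)$, let $\kappa_l$ and $\kappa_h$ be the two marginals of the probability measure proportional to $M_l/W$. For a port, let $\kappa_x=M_x$. Cells of size $o(n)$ are negligible throughout. Constants $C$ do not depend on $\cD$, $\theta$ or $s$.

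\step1 We bound fluctuations of $\kappa$ by fluctuations of a log-partition function.

Fix a kind of site (tails, heads or ports), a function $r:\Omega\to\mathbb Q_{>0}$, and a rational $\theta$. Let $\cT$ contain each site of this kind independently with probability $\theta$. At $x\in\cT$ we observe a \emph{probe} $y_x\in\{0,1,2\}$. It equals $1$ with probability $c\,r(\tau_x)/W_x$ and $2$ with probability $c/W_x$. Here $W_x$ is the weight of the edge at $x$, or $1$ for a port, and $c>0$ is a small constant.

We choose $\lambda$ so that $\lim_nh$ is differentiable at $\lambda$ and all of these countably many probed systems are stable. Let $\kappa^\theta$ refer to the probed system. Probes are less informative than pins, so
\begin{equation}\label{e.response}
\lim_n\avg_x\E|\kappa^\theta_x-\kappa_x|^2\le C\theta ,
\end{equation}
and the same holds if the probe at $x$ is omitted from $\kappa_x^\theta$.

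Let $X$ be the logarithm of the partition function of the probed posterior. Exchanging the partners of two tails in a cell changes $X$ by $O(1)$. Let $\psi(\kappa)=\log\sum_a\kappa(a)r(a)$ and $\psi_x=\psi(\kappa_x)$. Changing $y_x$ from $2$ to $1$ increases $X$ by $\psi(\kappa^\theta_x)$, computed without the probe at $x$.

Let $\cG\subset\cG'$ be generated by $\cD$, $\cT$, independent randomness and parts of $\pi$. Given $\cG'$, the probes are independent, with laws determined by $\cD$. We project onto functions of a single probe and use \eqref{e.response}:
\begin{multline}\label{e.probe}
\lim_n\frac1N\E\sum_{x\in\cT}\big|\E[\psi_x\mid\cG']-\E[\psi_x\mid\cG]\big|^2\\
\le C\lim_n\frac1N\E\big|\E[X\mid\cG',y]-\E[X\mid\cG,y]\big|^2+C\theta^2 .
\end{multline}

Let $B$ be a $\cD$-measurable union of cells, or an independent random set of edges, with $\lim\E|B|/N\le\zeta$. Let $\cG'$ reveal all of $\pi$, and let $\cG$ reveal $\pi$ outside $B$. The right side of \eqref{e.probe} is at most $C\zeta+C\theta^2$. Taking $\theta\asymp\sqrt\zeta$ gives
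\begin{equation}\label{e.noise}
\lim_n\avg_x\E\Var(\psi_x\mid\cD,\ \pi\text{ outside }B)\le C\sqrt\zeta .
\end{equation}

\step2 We compute the effect of a switching.

Let $(l,h)$ and $(l',h')$ be two uniformly chosen unprobed edges of a cell, and let $\pi'$ be obtained by exchanging $h$ and $h'$. It has the same law as $\pi$. Divide the posterior law of the four labels by the weights of the two edges, and normalize. The resulting measure is the same for $\pi$ and $\pi'$.

By Corollary~\ref{c.stable}(1), this measure asymptotically factorizes along $\{l,h\},\{l',h'\}$, and also along $\{l,h'\},\{l',h\}$. It is therefore asymptotically the product of its four marginals. Hence \emph{the four values of $\kappa^\theta$ are asymptotically the same under $\pi$ and $\pi'$}. Moreover, with $\Gamma(\kappa,\kappa')=\log\sum_{a,b}\kappa(a)W(a,b)\kappa'(b)$,
\[
X(\pi')-X(\pi)=\Gamma(\kappa^\theta_l,\kappa^\theta_{h'})+\Gamma(\kappa^\theta_{l'},\kappa^\theta_h)-\Gamma(\kappa^\theta_l,\kappa^\theta_h)-\Gamma(\kappa^\theta_{l'},\kappa^\theta_{h'})+o(1)
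\]
in probability.

Since $\Gamma$ is smooth, a Fourier expansion gives $\Gamma(\kappa,\kappa')=\mathsf B(\Psi(\kappa),\Psi(\kappa'))$. Here $\Psi$ is a Lipschitz map into a Hilbert space, and $\mathsf B$ is a Hilbert--Schmidt bilinear form. Thus
\begin{equation}\label{e.switch}
X(\pi')-X(\pi)=-\mathsf B\big(\Psi(\kappa^\theta_l)-\Psi(\kappa^\theta_{l'}),\ \Psi(\kappa^\theta_h)-\Psi(\kappa^\theta_{h'})\big)+o(1).
\end{equation}

The same argument applies without probes. Switching an edge with a uniform unrevealed edge of its cell resamples it. We deduce the following fact.
\begin{enumerate}
\item[($*$)] If at most half of each cell is revealed, then on average over $x$, the conditional expectation of a continuous function of $\kappa_x$ is asymptotically the same whether or not the edge at $x$ is revealed.
\end{enumerate}

\step3 We choose $\cD$.

Define $\cD_{j+1}$ by refining $\cD_j$ according to the value of $\E[\Psi(\kappa_x)\mid\cD_j]$, rounded to precision $1/(j+1)$. Call this rounded value $a_x$. It is constant on the tails of a cell of $\cD_{j+1}$, and on its heads. The numbers $\lim_n\avg_x\E|\E[\Psi(\kappa_x)\mid\cD_j]|^2$ increase with $j$ and are bounded.

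From now on $\cD=\cD_{j+1}$, and $\Lim$ denotes the limit in $n$ followed by a limit in $j$ along an ultrafilter. Averaging over half-edges, we have
\begin{equation}\label{e.saturate}
\Lim\avg_x\E\big|\E[\Psi(\kappa_x)\mid\cD]-a_x\big|^2=0 .
\end{equation}

\step4 We expand the fluctuations according to their degree.

Let $P_s$ be the conditional expectation given $\cD$ and a random set of edges, which contains each edge independently with probability $s$. Consider bounded functions $\varphi_x(\cD,\pi)$, possibly Hilbert-valued. Call them \emph{robust} if $\avg_x\E|\varphi_x(\pi)-\varphi_x(\pi')|\to0$ whenever $\pi,\pi'$ both have the correct law given $\cD$ and differ in $O(\sqrt n)$ places on average.

By Corollary~\ref{c.stable}(2), continuous functions of $\kappa_x$ are robust. Robustness is preserved by multiplication by $\cD$-measurable indicators, and by averaging over the matching in a $\cD$-measurable set of cells. We claim that for robust $\varphi$ and $s<1$,
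\begin{equation}\label{e.series}
Q_\varphi(s):=\Lim\avg_x\E|P_s\varphi_x-P_0\varphi_x|^2=\sum_{d\ge1}b_d(\varphi)s^d,\qquad b_d(\varphi)\ge0 .
\end{equation}

Assume that $P_0\varphi=0$. Give the edges independent uniform marks in $\{1,\dots,K\}$. Keep each mark with probability $s$, and reshuffle the edges of each other mark within each cell. Given the marks of all half-edges, the $K$ parts of $\pi$ are independent. By the Efron--Stein decomposition, the correlation of $\varphi$ before and after reshuffling is a polynomial in $s$ with nonnegative coefficients.

Compare this with reshuffling together all the edges of a cell that are not kept. In both cases we apply to these edges a conjugation-invariant random permutation with $O(\log n)$ cycles on average. Merging cycles turns either one into a uniform long cycle, so the two can be coupled at mean distance $O(\log n)$. By robustness, when $i$ marks are kept, the correlation is $Q_\varphi(i/K)$.

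Thus the Bernstein polynomials of the nondecreasing function $Q_\varphi$ have nonnegative coefficients and no constant term. Letting $K\to\infty$ proves \eqref{e.series}.

\step5 We show that the effect of a switching is quadratic.

Let $S$ be an independent random set of edges of density $s\le1/8$, and let $\theta\le s$. Let $P$ be the conditional expectation given $\cD$, $\cT$, $y$, and the edges that are in $S$ or probed. Set $v_x=\Psi(\kappa^\theta_x)-a_x$. For a cell $c$, let $\varrho_c^+$ be the average over its tails of
\[
\E\big[\,|P_{2s}\Psi(\kappa_x)-a_x|^2+|\kappa^\theta_x-\kappa_x|^2\ \big|\ \cD\big],
\]
and let $\varrho_c^-$ be the same average over its heads. For $l,l'$ uniform among the unprobed edges of $c\cap S$, we claim that
\begin{equation}\label{e.quadratic}
\E\big[(P[X(\pi')-X(\pi)])^2\ \big|\ \cD\big]\le C\varrho^+_c\varrho^-_c+o(1).
\end{equation}

In \eqref{e.switch} we may replace each $\Psi(\kappa^\theta_x)$ by $v_x$. Expanding gives four terms. By Step 2, a term $\mathsf B(v_l,v_h)$ can be evaluated under $\pi'$, where $l$ and $h$ are not matched. So it suffices to treat $\mathsf B(v_l,v_{h'})$.

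Let $\tilde v$ be computed from a second matching, conditionally independent of $\pi$ given the variables in $P$. Then
\[
\E\big[(P\,\mathsf B(v_l,v_{h'}))^2\mid\cD\big]\le C\,\E\big[\langle v_l,\tilde v_l\rangle\langle v_{h'},\tilde v_{h'}\rangle\mid\cD\big].
\]
Averaging over $l$ and $l'$, the right side becomes the expectation of a product of two empirical overlaps. Both are concentrated given $\cD$, by Corollary~\ref{c.stable}(3). Their means are averages of $\E[|Pv_x|^2\mid\cD]$, which are at most $C\varrho_c^\pm+o(1)$ by ($*$). This proves \eqref{e.quadratic}.

\step6 We show by induction on $d$ that $b_d(\varphi(\kappa))=0$ for every continuous $\varphi$ and every kind of site.

Assume this for all degrees below $d$. Take $s=4^{-i}$ and $\theta=s^{d+1/2}$. Call a cell \emph{good} if $\varrho_c^\pm\le C_1s^d$, for a large constant $C_1$.

Apply \eqref{e.series} to $\Psi(\kappa_x)$ restricted to any $\cD$-measurable set of cells. With \eqref{e.saturate}, this shows that the cells in which the first part of $\varrho^\pm_c$ exceeds $C_1s^d/2$ have vanishing total size. By \eqref{e.response} and Markov's inequality, the bad cells therefore contain at most $C\sqrt s\,N$ edges, in the sense of $\Lim$.

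In \eqref{e.probe}, let $\cG$ reveal the probed edges, and let $\cG'$ also reveal the edges of $S$ that lie in good cells. Reveal the latter one at a time. The variance of the increment of $X$ at $l$ is at most the mean square of the conditional expectation of $X(\pi')-X(\pi)$, given the earlier edges and the two switched ones. Here $l'$ is a uniform unrevealed tail of the cell.

By Jensen's inequality, we may condition on all of $S$ as well. Up to a constant factor and $o(1)$, we may then take $l'$ uniform in $c\cap S$. By \eqref{e.quadratic}, the right side of \eqref{e.probe} is at most $Cs\cdot s^{2d}+C\theta^2\le C\theta^2$.

Let $\psi^{\rm g}_x$ be the conditional expectation of $\psi_x$ given $\cD$ and the matching in the good cells. By ($*$), the left side of \eqref{e.probe} is at least $\theta(Q_{\psi^{\rm g}}(s)-Q_\psi(\theta))$. Since $Q_\psi(\theta)\le C\theta$, we obtain $Q_{\psi^{\rm g}}(s)\le C\theta$.

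The cells are independent given $\cD$, so $Q_\psi=Q_{\psi^{\rm g}}+Q_{\psi-\psi^{\rm g}}$. The last series also has no terms of degree below $d$. By \eqref{e.noise},
\[
Q_{\psi-\psi^{\rm g}}(s)\le s^dQ_{\psi-\psi^{\rm g}}(1)\le Cs^{d+1/4}.
\]
Hence $Q_\psi(s)=O(s^{d+1/4})$, and $b_d(\psi)=0$.

The functions $\psi$ span a dense subspace of the continuous functions on the simplex. Indeed, differentiating in $r$ at $r=1$ produces all monomials. Since $b_d$ is a bounded nonnegative quadratic form, the induction is complete.

We have shown that $Q_\psi(s)=0$ for $s<1$. By \eqref{e.noise},\[
Q_\psi(1)-Q_\psi(s)\le C\sqrt{1-s},
\]
so $Q_\psi(1)=0$. By density, this holds for the coordinates of $M_x$ at the ports. It remains to take a suitable $j$.
\end{proof}

\section{Quiet planting}\label{s.planting}

We return to the original model. A \emph{planted model} with $R$ colors is defined as follows. Each color specifies a pair of spins, one for tails and one for heads. We fix the empirical law $\varpi_n$ of the types of the vertices together with the colors of their half-edges. We require that the resulting assignments are allowed, and that each color occurs equally often on tails and heads.

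Draw a coloring $\tau$ uniformly among those with empirical law $\varpi_n$, and then draw $\pi$ uniformly among color-preserving bijections. The law $\mu(\varpi_n)$ of the pair of spins on an edge is determined by $\varpi_n$. Let $D_n$ be the relative entropy of the law of $\pi$ with respect to the uniform law.

\begin{proposition}\label{p.quiet}
For every $\eps>0$, there are $R$ and planted models with $R$ colors such that $\lim f(\mu(\varpi_n))\ge\lim E_n-\eps$ and $\lim D_n/m\le\eps$.
\end{proposition}

\subsection{Independent edges}
We first work with independent edges. Let $\mathcal E=P^+\times P^-$, where $P^\pm$ are sets of ports of size of order $n$. Norms and densities on $\mathcal E$ refer to the uniform probability measure.

A \emph{step kernel} is a function on $\mathcal E$ that is constant on products of classes of partitions of $P^+$ and $P^-$. A family of functions on $\mathcal E$ is \emph{tame} if it is uniformly bounded and, for every $\eta$, each member is within $\eta$ in $L^2$ of a step kernel whose number of classes depends only on $\eta$. Tameness is preserved by sums and by composition with continuous functions. It is also preserved by averaging, since by sampling an average is close to an average of boundedly many terms.

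Let $\sigma$ range over a set of size $e^{O(n)}$. Let $H(\sigma,g)=O(n)$ be a symmetric function of a list $g$ of edges. We assume that the increments $e\mapsto H(\sigma,g+e)-H(\sigma,g)$ form a tame family, bounded by $b\ge1$.

Fix $A\ge1$ and $m'\asymp n$. For a law of $(\sigma,G)$ with $G\in\mathcal E^{m'}$, let $\KL(G)$ be the relative entropy of $G$ with respect to the uniform law, and set
\begin{align*}
J&=\E H(\sigma,G)+\Ent(\sigma\mid G)-A\KL(G)\\
&=\E H(\sigma,G)+\Ent(\sigma,G)+(A-1)\Ent(G)-Am'\log|\mathcal E| .
\end{align*}

Call the law \emph{$(k,R)$-planted} if two conditions hold. First, the last $m'-k$ edges are independent and uniform. Second, there is a jointly distributed coloring of the first $k$ indices with $R$ colors such that, given $\sigma$, the coloring and the last edges, the law is invariant under permuting the heads within each color. Let $V(k,R)$ be the supremum of $J$ over such laws. By the Gibbs principle, $V(0,1)=\E\log\sum_\sigma e^{H(\sigma,G)}$ with $G$ uniform.

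\begin{proposition}\label{p.convert}
We have $\sup_R\lim_n\,(V(m',R)-V(0,1))/n\ge0$.
\end{proposition}

\begin{proof}
Fix a small $\eps$. Let $r_i=\lfloor\eps^{i+1}n\rfloor$ for $0\le i\le\lceil3b/\eps\rceil+1$, and let $r_*$ be the smallest of these numbers. We write $\omega(\eps)$ for quantities that tend to $0$ with $\eps$ and depend only on $A$ and $b$.

Given $R$ and $k\le m'-\eps n$, we will find $R'$ independent of $n$, and $r\in\{r_i\}$, such that along the ultrafilter
\begin{equation}\label{e.step}
V(k+r,R')\ge V(k,R)-\omega(\eps)r .
\end{equation}
This suffices. Indeed, we apply \eqref{e.step} a bounded number of times, until fewer than $\eps n$ edges remain. We replace those by fresh uniform edges of a new color, at cost at most $2b\eps n$.

\step1 We construct a near-optimal law with tame dependence on the last edges.

Let $G_0$ be the first $k$ edges and $g=(e_1,\dots,e_v)$ the others. Let $\chi$ be the orbit of $\sigma$, $G_0$ and the coloring under color-preserving permutations of heads. A $(k,R)$-planted law is a family of laws $\rho^g$ on orbits. Up to a constant, $J$ is the average over $g$ of $F_g(\rho^g)$, where
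\[
F_g(\rho)=\E_\rho H+\Ent_\rho(\sigma,G_0)+(A-1)\Ent_\rho(G_0).
\]

We use the Blahut--Arimoto iteration \cite{Bla}. Let $\rho_0$ be the image of the uniform law, and let $\rho_{i+1}\propto\rho_i\exp(\nabla F_g(\rho_i)/A)$. By data processing,
\[
0\le F_g(\rho)+\nabla F_g(\rho)\cdot(\rho'-\rho)-F_g(\rho')\le A\KL(\rho'\|\rho).
\]
It follows that, for every $\rho$,
\[
F_g(\rho)-F_g(\rho_{i+1})\le A\big[\KL(\rho\|\rho_i)-\KL(\rho\|\rho_{i+1})\big].
\]
Taking $\rho=\rho_i$ shows that $F_g(\rho_i)$ increases. For a maximizer $\rho$, comparison with $\rho_0$ gives $\KL(G_0)=O(n)$, hence $\KL(\rho\|\rho_0)=O(n)$. So after a number of iterations independent of $n$, we obtain a law with $J\ge V(k,R)-\eps r_*$. It is symmetric in $g$.

Let $z_i(\chi,e)=\log(\rho_i^{g+e}(\chi)/\rho_i^g(\chi))$, so that $z_0=0$. Up to normalization, $A(z_{i+1}-z_i)$ is the conditional expectation given $\chi$ of
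\[
H(\,\cdot+e)-H-\log\E_{\rho_i^g}[e^{z_i}\mid\sigma,G_0]-(A-1)\log\E_{\rho^g_i}[e^{z_i}\mid G_0].
\]
The normalization is again the logarithm of an average of exponentials. By induction, the functions $z_i(\chi,\cdot)$ form a tame family. The conditional density of $e_j$ given $\chi$ and $e_{<j}$ is a normalized average of functions $e^{z_i(\chi,\cdot)}$, so these densities are tame as well.

\step2 We soften the planted edges.

Given $\chi$, list the colored heads of $G_0$ in uniformly random order. Draw a matching $\pi$ from the $k$ tails to this list, with edge weights $W=\gamma+\mathbf 1\{\text{equal colors}\}$. Let $\tilde G_0$ be the resulting edges.

Expand the product of the weights. This shows that $\tilde G_0$ can be obtained from $G_0$ by uniformly permuting the heads in a random set $B$ of indices. If $B$ has $k_c$ elements of color $c$, its probability is proportional to $\gamma^{|B|}|B|!/\prod_ck_c!$, hence at most $(\gamma R)^{|B|}$. For small $\gamma$ we thus have $2b\,\E|B|+A\Ent(B)\le\eps r_*$.

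Given $B$, the reshuffling is doubly stochastic and does not decrease entropies. So replacing $G_0$ by $\tilde G_0$ lowers $J$ by at most $\eps r_*$. Let $\cV$ consist of $\sigma$, the tails, the list of heads and $\pi$. This is $(\sigma,\tilde G_0)$ together with an independent uniform permutation.

\step3 We choose $r$.

In the law of Step 1, replace the last $r\ge r_*$ edges by fresh uniform ones. The result is still $(k,R)$-planted. The energy drops by at most $2br$, and $\Ent(G)$ does not decrease. The entropy $\Ent(\sigma,G)$ increases by the information that these edges carry on $(\sigma,G_0)$, given the other $e_j$. By near-optimality, this information is at most $2br+\eps r_*$. Passing to $\cV$ adds at most $\Ent(B)$.

Let $\Lambda_j$ be the conditional density of $e_j$ given $(\cV,e_{<j})$, and let $\alpha_j=\E\int\Lambda_j\log\Lambda_j$. By exchangeability, for $l\ge j$,
\[
\alpha_l-\alpha_j=\E\KL(\Lambda_l\|\Lambda_j)\ge0 .
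\]
The last $r_*$ of the $\alpha_j$ sum to at most $3br_*$, so $\alpha_j\le3b$ for $j\le v-r_*+1$. By the pigeonhole principle, there is $i$ with $\alpha_{v-r_{i+1}}-\alpha_{v-r_i+1}\le\eps$. We set $r=r_i$ and $j=v-r+1$. By Pinsker's inequality,
\begin{equation}\label{e.stale}
\frac1r\sum_{l=j}^v\E\|\Lambda_l-\Lambda_j\|_1\le C\sqrt\eps .
\end{equation}

\step4 We approximate $\Lambda_j$ by a step kernel that is measurable with respect to an admissible $\cD$.

By Step 1, the density of $e_j$ given $(\chi,e_{<j})$ is within $\eps$ in $L^1$ of a kernel $(x,x')\mapsto K(\xi_x,\xi_{x'})$. Here the label $\xi_x$ takes boundedly many values: it records the class of the port $x$ and the rounded table of the step kernel.

We are now in the setting of Section~\ref{s.locality}. The hidden labels are the colors and the $\xi_x$. The public variable $Z$ consists of $\sigma$, the tails, the list of heads, $e_{<j}$, and the number of edges of each color. Let $U$ denote the pins together with these numbers. Choose $\lambda$ as in Proposition~\ref{p.local}, and so small that $\Ent(U)\le\eps r/2$.

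For $j\le l\le v-r_{i+1}$, exchangeability gives
\[
I(e_j;U\mid\cV,e_{<j})\le(\alpha_l-\alpha_j)+I(e_l;U\mid\cV,e_{<l}).
\]
Averaging over $l$ bounds the left side by $2\eps$. So $\Lambda_j$ is within $C\sqrt\eps$, in expected $L^1$ norm, of the density of $e_j$ given $O$.

That density is within $\eps$ of $\E[K(\xi_x,\xi_{x'})\mid O]$. By Corollary~\ref{c.stable}(1), the latter is asymptotically a fixed bilinear function of $(M_x,M_{x'})$. Use Proposition~\ref{p.local} to replace $M_x$ by a rounding of $\E[M_x\mid\cD]$, and normalize. We obtain a $\cD$-measurable probability density $\Lambda'$, which is a step kernel with boundedly many classes and satisfies
\begin{equation}\label{e.absorb}
\E\|\Lambda'-\Lambda_j\|_1\le C\sqrt\eps .
\end{equation}

\step5 We resample the last $r$ edges.

Let $\Upsilon=\exp(\eps^{-1/4})$ and $\vartheta=\int(\Lambda'-\Upsilon)_+$. Since $\alpha_j\le3b$, we have $\E\vartheta\le Cb\eps^{1/4}$. Given $\cD$, replace the last $r$ edges by independent edges $e'_l$ with density $\Lambda'\wedge\Upsilon+\vartheta$, independent of $\pi$.

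Color the first $k$ edges by their cells, and each new edge by the classes of its endpoints. After reordering, the new law is $(k+r,R')$-planted, with $R'$ bounded. It remains to estimate its value of $J$.

Given $(\cV,e_{<j})$, generate the original edges $e_l$ successively from the $\Lambda_l$, independently of $\cD$. Couple $e'_l$ with $e_l$ according to three cases.
\begin{enumerate}
\item With subdensity $\Lambda'\wedge\Upsilon\wedge\Lambda_l$, we have $e'_l=e_l$.
\item With subdensity $(\Lambda'\wedge\Upsilon-\Lambda_l)_+$, of mass $t_l$, the edge $e'_l$ is drawn afresh.
\item With probability $\vartheta$, it is drawn afresh and uniformly.
\end{enumerate}
By \eqref{e.stale} and \eqref{e.absorb}, the average of $\E t_l$ is at most $C\sqrt\eps$. Hence the energy changes by at most $\omega(\eps)r$, and the list $\iota$ of cases has entropy at most $\omega(\eps)r$.

Let $Y$ denote all the other edges, with or without $\sigma$. Given $Y$, the original edges have entropy at most $\Ent(\iota)$, plus the entropy of the common edges given $(\iota,Y)$, plus $\log|\mathcal E|$ for each remaining edge on average. The new edges have at least the entropy of the common edges given $(\iota,Y)$, plus that of the fresh edges given everything else.

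A fresh edge has entropy $\log|\mathcal E|$ in case (3), and at least $\log|\mathcal E|-\log(\Upsilon/t_l)$ in case (2). So each of $\Ent(G)$ and $\Ent(\sigma,G)$ decreases by at most
\[
\Ent(\iota)+\sum_l\E\big[t_l\log(\Upsilon/t_l)\big]\le\omega(\eps)r .
\]
This proves \eqref{e.step}.
\end{proof}

\subsection{Return to matchings}

\begin{proof}[Proof of Proposition~\ref{p.quiet}]
Let $P^+$ be the set of pairs formed by a tail and a \emph{round} in $\{1,\dots,K\}$. Let $P^-$ be the set of heads, and let $m'=Km$. Call an edge isolated if no other edge of its round shares its tail or its head. Round after round, \emph{accept} the isolated edges whose two ends are still unmatched.

For uniform $G$, the unmatched fraction asymptotically satisfies $x_{i+1}=x_i-e^{-2}x_i^2$, so $x_K\to0$ as $K\to\infty$. By symmetry, completing the accepted edges uniformly gives a uniform bijection $\pi$.

Let $\mu$ be the sum of the masses $m^{-1}\delta_{(\sigma_l,\sigma_h)}$ over the accepted edges $(l,h)$. We set
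\[
H=\beta m\min\{f(\mu'):\mu'\ge\mu\text{ a probability measure}\}.
\]
The graph of isolated edges has bounded degrees. The effect on $\mu$ of adding an edge is determined by neighborhoods of bounded radius of its two ends in this graph, unless those neighborhoods meet. The neighborhoods record the spins, and whether each half-edge has zero, one or more edges in each round. So the increments of $H$ are tame. Moreover,
\[
V(0,1)\ge\beta m(E_n-Cx_K-o(1)).
\]

Apply Proposition~\ref{p.convert} and complete the accepted matching uniformly. We use that $\Ent(\sigma\mid G)\le Cm$, and that $\KL(\pi)\le\KL(G)$ by data processing. We obtain a law with
\begin{equation}\label{e.planted}
\E f(\mu_{\sigma,\pi})-\frac A{\beta m}\KL(\pi)\ge E_n-Cx_K-\frac C\beta-o(1).
\end{equation}

Permuting heads among accepted edges of the same round does not change which edges are accepted. Color each accepted edge by its previous color, its round and its two spins. Color each completing edge by its two spins, using new colors. Given the colors of all half-edges, $\pi$ is then uniform among color-preserving bijections.

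Now symmetrize over permutations of vertices of the same type. This does not increase $\KL(\pi)$, and produces a mixture of polynomially many planted models. The value of $\KL(\pi)$ for the mixture is at least the average of their $D_n$, minus $O(\log n)$. So one of these models satisfies \eqref{e.planted}. We choose $K$ and $\beta$ large, and then $A$ large, using that $f$ is bounded.
\end{proof}

\section{From planted models to protocols}\label{s.protocol}

Fix planted models as in Proposition~\ref{p.quiet}. Let $\varpi=\lim\varpi_n$, let $q$ be the limiting law of the color of an edge, and let $\eps_0=\lim D_n/m$. Fix $\gamma\in(0,1/4)$ and $w$. We call an offset \emph{active} if it is less than $w'=\lfloor(1-2\gamma)w\rfloor$.

Consider the following random tree. The root is drawn from $\varpi$, and half-edges receive independent uniform offsets. An inactive half-edge is left dangling. An active half-edge of color $c$ is joined to a new independent vertex, which is drawn from $\varpi$ weighted by its number of half-edges of color $c$ and of the opposite kind. The edge uses one of those half-edges, chosen uniformly. Vertices have \emph{heights}: the head of an edge is higher than its tail by the offset.

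We let the vertices reveal their colors when their own clocks reach $0$, and pass on what they know. For a half-edge $a$, define its \emph{view} $V^\ell_t$ of depth $\ell$ at time $t$ as follows. It is blank if $\ell=0$ or $t<-T$. Otherwise it consists of:
\begin{itemize}
\item the type of the vertex, the index of $a$, and the offsets at the vertex;
\item the colors at the vertex, if $t\ge0$;
\item for each other active half-edge of the vertex, the views of depth $\ell-1$ of its partner that are due before $a$ speaks at time $t$.
\end{itemize}
The views increase with $\ell$, $t$ and $T$. As $\ell,T\to\infty$, they increase to a limit $X_t$. It consists of the shape, types and offsets of the half-tree behind $a$, and the colors at some vertices of relative height at most $t$.

For a typical active edge, let $X_s$ and $X'_t$ be these limits at the tail and at the head. They are independent given the color of the edge, and their joint law does not depend on its offset. We set
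\[
g(s,t)=I(X_s;X'_t)\le\Ent(q),\qquad g_\infty=\lim_{t\to-\infty}g(t,t).
\]

\subsection{The far past}

\begin{lemma}\label{l.past}
We have $g_\infty\le\eps_0/\gamma$.
\end{lemma}

\begin{proof}
Let $\tau$ consist of $L$ independent planted colorings, indexed by $\Z/L\Z$. We add $\lfloor(1-\gamma)Lm\rfloor$ edges. Each independently draws a color from $q$, a uniform copy $a$, and a copy $a'$. For an \emph{internal} edge $a'=a$, and for a \emph{coupling} edge $a'-a$ is a uniform active offset. The edge joins a uniform free tail of its color in copy $a$ to a uniform free head of its color in copy $a'$. Running out of half-edges is exponentially unlikely, and we ignore this event. The order in which the edges are added is then irrelevant.

Given $\tau$, the density of the next edge $(l,h)$ with respect to a uniform free pair in the copies $a,a'$ is $\Lambda+o(1)$, where
\[
\Lambda=\sum_{c:\,q_c>0}\frac{\mathbf 1\{\tau_l=\tau_h=c\}}{q_c}.
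\]
Let $O$ consist of the earlier edges and any side information on $\tau$. Then the next edge carries information
\begin{equation}\label{e.increment}
\Ent(q)-\alpha+o(1),\qquad \alpha=\E\,\Phi(\E[\Lambda\mid O])\ge-o(1),
\end{equation}
about $\tau$. Here $\Phi(x)=x\log x$, and the expectation is taken over a uniform free pair.

\step1 We show that internal and coupling edges carry the same total information, up to $o(m)$.

Let the first $j$ edges be coupling edges and the others internal, with $j$ uniform and public. Leave out edge $j+1$. Pin the colors at a small rate $\lambda$ at which this system is stable. We compare the values of $\alpha$ for the two kinds of missing edge.

By Corollary~\ref{c.stable}(1), $\alpha$ is asymptotically the average of a fixed continuous function of $(M_l,M_h)$, over the free tails of copy $a$ and the free heads of copy $a'$. By Corollary~\ref{c.stable}(3), the empirical law of $M$ over the free tails of a copy is close to a function of $(\tau,j)$. The same holds for the free heads.

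This function does not depend on $\tau$, since any two colorings differ by a permutation of vertices that preserves the model. By cyclic symmetry, it does not depend on the copy either. So the two values of $\alpha$ agree asymptotically. We sum over $j$. The pins change the total information by $O(\lambda Lm)$, and we let $\lambda\to0$.

\step2 We show that this information is at least $L[(1-\gamma)m\Ent(q)-D_n]-o(m)$.

Internal edges reveal a sample of the planted matching of each copy. It can be turned into a uniform sample of $(1-\gamma)m$ edges by adding and removing $o(m)$ edges. This changes the information by $o(m)$. Indeed, the sets of endpoints of these edges and their colors have entropy $o(m)$, and given these data the edges say nothing more about $\tau$.

In one copy we have $I(\tau;\pi)=m\Ent(q)-D_n+o(m)$. The $\gamma m$ edges outside a uniform sample carry at most $\gamma m\Ent(q)+o(m)$. The claim follows.

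\step3 Conclusion.

Use coupling edges only, and reveal the colors in $w$ consecutive copies. This lowers the information carried by the edges by at most $Cwm$. By \eqref{e.increment}, the values of $\alpha$ then sum to at most $LD_n+Cwm+o(m)$.

Consider one of the last $\gamma Lm$ edges. By Jensen's inequality, $\alpha$ decreases if we keep only bounded neighborhoods of $l$ and $h$ in the graph of the first $Lmw'/w$ edges. These neighborhoods converge to two independent half-trees, in which the colors are revealed at the heights that lie over the $w$ chosen copies. Letting their radius grow, $\alpha+o(1)$ is at least the mutual information between two such half-trees joined by an edge.

Any path from the root to a vertex of relative height below $-L-w$ meets a revealed vertex. By the Markov property of the tree and data processing, this mutual information is at least $g(t,t)$ for $t<-L-w$. Hence $\gamma g_\infty\le\eps_0+Cw/L$, and we let $L\to\infty$.
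\end{proof}

\subsection{The protocol}
Let every active half-edge speak its views $V^\ell_t$, and let inactive ones speak blanks. Let each vertex output the spins given by its colors. This defines laws $p_u$, and a law $\mathsf P$ for the history of the root. They satisfy (P2), but not (P1).

Let $\mathsf Q$ be the law in which spoken letters and the output have the same conditional laws as under $\mathsf P$, while heard letters follow (P1). We call $\KL(\mathsf P\|\mathsf Q)$ the \emph{defect}.

\begin{lemma}\label{l.defect}
For suitable $\ell$ and $T$, the defect is at most $C(g_\infty+(1+\Ent(q))/w')$, where $C$ depends only on the degrees.
\end{lemma}

\begin{proof}
The defect is the sum, over heard letters, of the information that the history of the listener carries on the letter, given the transcript so far. We treat the letters heard on a typical active head with offset $u$; tails are handled in the same way.

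Write $V_s$ and $V'_t$ for the views of depth $\ell$ of the tail and the head, and $V^+_t$ for the view of depth $\ell+1$ of the head. In $V^+_t$ we include what the head has heard even when $t<-T$. When $V_s$ is spoken, the transcript amounts to $(V_{s-1},V'_{s-u-1})$. The history of the listener is a function of the transcript and of $V^+_{s-u+1}$. So the contribution of $V_s$ is at most
\[
\Delta_s=I(V_s;V^+_{s-u+1}\mid V_{s-1},V'_{s-u-1}).
\]

For $s\ge1$, the view $V_{s-1}$ contains the color of the edge, and $\Delta_s=0$. For $s\le s_0<0$, we have $\Delta_s\le I(V_s;V^+_{s_0+1}\mid V_{s-1})$. These terms sum to at most $g(s_0,s_0+1)$, which is at most $g_\infty+1/w'$ if $s_0$ is sufficiently negative.

For each of the finitely many remaining $s$, as $\ell,T\to\infty$, the term $\Delta_s$ converges to
\[
g(s,s-u+1)-g(s-1,s-u+1)-g(s,s-u-1)+g(s-1,s-u-1).
\]
The mixed increments of $g$ over unit squares are conditional mutual informations. They are nonnegative, and sum to at most $\Ent(q)$. As $s$ and $u$ vary, each unit square occurs at most twice. Averaging over the $w'$ active offsets bounds the sum by $2\Ent(q)/w'$.
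\end{proof}

\begin{lemma}\label{l.correct}
If the defect is at most $\delta<1$, there is a protocol with the same laws $p_u$ whose history is within $3\delta^{1/4}$ of $\mathsf P$ in total variation.
\end{lemma}

\begin{proof}
Let $\eta=\delta^{1/4}$. The vertex declares itself \emph{faulty} at the start with probability $\eta$. Otherwise it follows $\mathsf Q$, and becomes faulty as soon as the likelihood ratio $d\mathsf P/d\mathsf Q$ of its history falls below $1-\eta$. At every time, the law of the non-faulty histories is then dominated by $\mathsf P$. By the inequalities of Doob and Pinsker, the vertex ends up faulty with probability at most $\eta+\sqrt{2\delta}/\eta\le3\eta$.

It remains to restore (P2). Fix a kind of half-edge, an offset $u$, and a step at which it speaks. For a partial transcript $a$, let $r(a)$ be the probability that a typical such half-edge is non-faulty with transcript $a$ just before this step. Let $r(ax)$ be the probability that, in addition, it speaks $x$. By domination, $r\le p_u$.

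A faulty vertex speaks $x$ on this half-edge with probability
\[
\frac{p_u(ax)-r(ax)}{p_u(a)-r(a)} .
\]
It hears according to (P1) and outputs any allowed assignment. By induction over the steps, the partial transcript has exactly the law given by $p_u$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.formula} and \ref{t.algorithm}]
Fix small $\gamma$ and $\delta$. Apply Proposition~\ref{p.quiet} with $\eps=\gamma\delta$. Then choose $w$ so large that $(1+\Ent(q))/w'\le\delta$ and $w'/w\ge1-3\gamma$. By Lemmas~\ref{l.past} and~\ref{l.defect}, the defect can be made at most $C\delta$. Let $\cP$ be the protocol given by Lemma~\ref{l.correct}.

Under $\mathsf P$, the transcript of an active edge determines its color, hence both of its spins. So $\mu_\cP$ is within $C(\gamma+\delta^{1/4})$ of $\lim\mu(\varpi_n)$, with $C$ depending only on the vertex types and $\nu$. It follows that
\[
\sup_\cP f(\mu_\cP)\ge\limsup E_n .
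\]
Together with Proposition~\ref{p.lower}, this proves Theorem~\ref{t.formula}. Theorem~\ref{t.algorithm} then follows from Proposition~\ref{p.algorithm}.
\end{proof}

\section{Interpretations of the main results}\label{s.interpretation}

When $w=1$ all clocks agree, and a protocol is a local algorithm on the original graph. For diluted models, Theorem~\ref{t.formula} thus explains the resemblance between un-inverted formulas and algorithmic thresholds. The optimum and the performance of local algorithms are the same supremum, taken with or without offsets.

With offsets, a vertex may hear a letter that its neighbor speaks only later on its own clock. On the original graph the clocks cannot be synchronized around cycles, so the protocol becomes a fixed-point equation. Proposition~\ref{p.lower} shows that this equation has approximate solutions, but gives no way to find them. On the coupled graph, the index of a copy synchronizes the clocks, and the same equation is solved in a single sweep.

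Our results concern zero temperature only. The proof gives no bound on $w$, $T$ or the size of the alphabet in terms of $\eps$.

\end{document}
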